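\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Regularity of K\"ahler--Einstein metrics with large cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the K\"ahler--Einstein equation with cone angle $2\pi\beta>2\pi$ along a smooth divisor $D\subset X$. For every such angle and in every dimension, we prove that the weak solution is a cone metric of angle $2\pi\beta$ along an open subset of $D$ which carries the whole volume of $D$. The exceptional set cannot be removed. For every angle larger than $3\pi$ and in every dimension at least two, there is a smooth pair with $K_X+(1-\beta)D$ ample which has no K\"ahler--Einstein cone metric.
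\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler manifold of complex dimension $n$, and let $D$ be a smooth divisor cut out by a section $s$ of a Hermitian line bundle. The flat cone of angle $2\pi\beta$ is the metric
\[
|z|^{2\beta-2}|dz|^2+|dw|^2,\qquad (z,w)\in\C\times\C^{n-1}.
\]
To find canonical metrics with this behavior along $D$, one looks for a bounded $\omega_0$-plurisubharmonic function $\varphi$ with
\begin{equation}\label{eqn:ma}
\omega^n=|s|^{2\beta-2}e^{f-\mu\varphi}\omega_0^n,\qquad \omega=\omega_0+\ddb\varphi,
\end{equation}
where $f$ is smooth and $\mu\in\mathbb R$. This includes the K\"ahler--Einstein equation $\Ric\omega=\mu\omega+2\pi(1-\beta)[D]$. For $\mu<0$ there is a unique solution, and the same holds up to a constant for $\mu=0$ if the total masses agree \cite{Yau,Kol}. The question is whether $\omega$ really is a cone metric.

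For $\beta<1$ it is. Building on Donaldson's linear theory \cite{Don} or on the maximum principle, this was proved in increasing generality by Brendle \cite{Bre}, Campana, Guenancia and P\u aun \cite{CGP}, Jeffres, Mazzeo and Rubinstein \cite{JMR}, and Guenancia and P\u aun \cite{GP}. Asymptotic expansions are given in \cite{JMR,YZ}, and the corresponding flow was studied by Chen and Wang \cite{CW}.

In complex dimension one, the restriction $\beta<1$ is not needed. Troyanov \cite{Tro} treated the elliptic problem with arbitrary angles. Yin \cite{Yin} proved that the conical Ricci flow exists for all time for arbitrary angles and has a full expansion at the cone points. (Our $\beta$ is $\beta+1$ in \cite{Yin}.)

This paper deals with \eqref{eqn:ma} for $\beta>1$ and $n\ge2$. The equation goes back to Yau \cite{Yau}. It is known that $\omega$ is smooth away from $D$ and that $\omega\le C\omega_0$. These facts do not say how many eigenvalues of $\omega$ vanish along $D$. As far as we know, it was not known in general whether $\omega$ is conical at even one point of $D$. There are two difficulties. The Ricci current is negative along $D$, so the usual proof of a lower bound for $\omega$ fails. Moreover, the function $\re(z\bar w)$ is harmonic on the flat cone, has degree $1+1/\beta<2$, and is not pluripotentially trivial: its complex Hessian is unbounded. Hence the Schauder estimate of \cite{Don} is false.

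The function $\re(z\bar w)$ comes from a shear $w\mapsto w+\lambda z$, and $\lambda$ need not vary holomorphically along $D$ (see Remark \ref{rem:semiflat}). The definition of a cone metric has to allow for this. We write $\omega|_D=\omega_0|_D+\ddb(\varphi|_D)$.

\begin{defn}\label{defn:regular}
A point $p\in D$ is \emph{regular} if there are holomorphic coordinates $(z,w)$ centered at $p$, with $D=\{z=0\}$, such that the following hold near $p$.
\begin{enumerate}[(a)]
\item $\omega|_D$ is a H\"older continuous, positive definite metric $h$.
\item There is a homeomorphism $\Phi(z,w)=(z,\phi(z,w))$, equal to the identity on $D$ and a diffeomorphism away from $D$, such that the metric $g$ of $\omega$ satisfies
\[
|\Phi^*g-g_\beta|_{g_\beta}\le C|z|^\alpha,\qquad g_\beta=a(w)|z|^{2\beta-2}|dz|^2+h_{i\bar j}(w)dw_id\bar w_j.
\]
Here $\alpha>0$, and $a$ is positive and H\"older continuous.
\end{enumerate}
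The other points of $D$ form a closed set $\Sigma$, the \emph{singular set}.
\end{defn}

Our main theorem says that $\omega$ is a cone metric almost everywhere along $D$, whatever the angle.

\begin{thm}\label{thm:main1}
Let $n\ge2$, $\beta>1$ and $\mu\in\mathbb R$, and let $\varphi$ be any bounded solution of \eqref{eqn:ma}. Then the regular set carries the whole volume of $D$:
\[
\int_{D\setminus\Sigma}(\omega|_D)^{n-1}=\int_D\omega_0^{n-1}.
\]
If $\beta<2$, the regular set is also dense in $D$.
\end{thm}

For the K\"ahler--Einstein metrics of negative curvature, there are no singular points at all when the angle is close to $2\pi$.

\begin{thm}\label{thm:main2}
Suppose that $K_X$ is ample. There is $\beta_0>1$, depending on $(X,D)$, such that for $1<\beta<\beta_0$ the solution of $\Ric\omega=-\omega+2\pi(1-\beta)[D]$ has $\Sigma=\emptyset$.
\end{thm}

For larger angles the situation differs both from the case $\beta<1$ and from the case $n=1$. The theorem of Aubin and Yau is false for cone metrics.

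\begin{thm}\label{thm:main3}
For every $n\ge2$ and every $\beta>3/2$, there is a projective manifold $X$ with a smooth divisor $D$ such that $K_X+(1-\beta)D$ is ample and the unique solution of $\Ric\omega=-\omega+2\pi(1-\beta)[D]$ with bounded potential has $\Sigma\neq\emptyset$. In fact, $\omega|_D$ is not bounded below by any K\"ahler form.
\end{thm}

We do not know whether singular points occur for $1<\beta\le3/2$, or whether $\Sigma$ is always a null set for $\omega_0^{n-1}$ as well. We do not treat the flow.

The proof of Theorem \ref{thm:main1} slices a neighborhood of $D$ by the hypersurfaces $z=\mathrm{const}$. An energy estimate with a logarithmic weight shows that their orthogonal complement is nearly integrable at most points. This gives almost holomorphic discs transverse to $D$, around which the potential is uniformly close to that of the flat cone on one small scale. An $\eps$-regularity theorem then takes over. Several ingredients have well known ancestors. The discs are approximate leaves of a Monge--Amp\`ere foliation. The subharmonicity of the volume density of the slices is in the spirit of Bedford and Burns \cite{BB}, of Berman and Berndtsson \cite{BeBe}, and of the slicing theorem of Cheeger and Naber \cite{CN}. The $\eps$-regularity theorem follows the scheme of Caffarelli \cite{Caf} and Savin \cite{Sav}. The singularity in Theorem \ref{thm:main3} is modeled on Whitney's cusp \cite{Whi}.

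Section \ref{sec:close} contains the $\eps$-regularity theorem and the proof of Theorem \ref{thm:main2}. Section \ref{sec:approx} gives estimates for smooth approximate solutions. Theorems \ref{thm:main1} and \ref{thm:main3} are proved in Sections \ref{sec:discs} and \ref{sec:cusp}. One lemma, which rests on Cheeger--Colding theory, is proved in the appendix.

We finish with conventions. Put $k=\beta-1$. The unit ball of $\C\times\C^{n-1}$ is $B$. We write $\det u$ for $\det(u_{a\bar b})$, understood in the sense of Bedford and Taylor \cite{BT}, whose comparison principle we use freely. We measure potentials modulo pluriharmonic functions:
\[
\norm{u}_\Omega=\inf\Big\{\sup_\Omega|u-\ell|:\ \ell\text{ pluriharmonic on }\Omega\Big\}.
\]
The upper bound for $\omega$ is used in the following form \cite{Yau,Pau,BBEGZ}. If $\omega^n=e^G\omega_0^n$ with $|\varphi|\le K$, $G\le K$ and $\ddb G\ge-K\omega_0$, then
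\begin{equation}\label{eqn:upper}
\omega\le C(K)\omega_0 .
\end{equation}
The same bound holds if a bounded $\omega_0$-plurisubharmonic function, times a constant, is subtracted from $G$ \cite{BBEGZ}. This covers \eqref{eqn:ma} with $\mu>0$. In particular $\varphi$ is bounded in $C^{1,1/2}$, and $\omega|_D$ has bounded coefficients.

\begin{rem}\label{rem:semiflat}
The map $\Phi$ cannot be taken holomorphic in general. For $|z|<1$, the semi-flat potential
\[
u=\frac{|w|^2-\re(\bar zw^2)}{1-|z|^2}+\frac{|z|^{2\beta}}{\beta^2}-\frac{|z|^{2\beta+2}}{(\beta+1)^2}
\]
solves $\det u=|z|^{2k}$. Indeed, its first term is harmonic on the lines $w=b+z\bar b$, and $u_{w\bar w}=(1-|z|^2)^{-1}$. The kernel of $\ddb u$ along $z=0$ is spanned by $\partial_z+\bar w\partial_w$, which is not holomorphic.
\end{rem}

\section{Solutions close to the flat cone}\label{sec:close}

For $\gamma\ge1$, let
\[
U_\gamma=\gamma^{-2}|z|^{2\gamma}+|w|^2,\qquad S_t(z,w)=(t^{1/\gamma}z,tw).
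\]
We drop the index of $U_\gamma$ when it is clear. The goal of this section is the following.

\begin{thm}\label{thm:eps}
For $\beta>1$ there is $\delta_*>0$ with the following property. Let $u\in C(\bar B)$ be plurisubharmonic and smooth away from $z=0$. If
\[
\det u=|z|^{2k}e^F,\qquad \norm{u-U_\beta}_B+\norm{F}_{C^{0,1}(B)}\le\delta_*,
\]
then the origin is a regular point of $\ddb u$. One $\delta_*$ works for all $\beta\in(1,5/4]$.
\end{thm}

The point is that all the harmonic functions which obstruct the Schauder estimate come from symmetries. Let $\mathcal G$ be the group of maps
\[
T(z,w)=(az,Aw+P(z)),\qquad a>0,\quad a^\gamma|\det A|=1,
\]
where $P$ is a $\C^{n-1}$-valued polynomial with $P(0)=0$ and $\deg P\le\gamma$. The equation $\det u=|z|^{2\gamma-2}$ is preserved by $u\mapsto u\circ T$ and by $u\mapsto t^{-2}u\circ S_t$. We measure $|T-\id|$ by the coefficients. Since $\deg P\le\gamma$,
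\begin{equation}\label{eqn:conj}
|S_tTS_t^{-1}-\id|\le|T-\id|\qquad\text{for }t\le1.
\end{equation}
Constants in this section depend on $n$ and $\gamma$, and are uniform for $\gamma\in[1,5/4]$.

\subsection{The linearized equation}

\begin{lem}\label{lem:harmonic}
There is $\alpha_0>0$ such that the following holds. Suppose that $|h|\le2$ and
\[
|z|^{2-2\gamma}h_{z\bar z}+\sum_jh_{w_j\bar w_j}=0\qquad\text{on }B\setminus\{z=0\}.
\]
Then $h$ extends continuously to $B$. For small $t$, we have on $S_t(3B)$
\begin{equation}\label{eqn:expand}
h=\ell+a\gamma^{-2}|z|^{2\gamma}+\langle qw,w\rangle+2\re\langle w,P(z)\rangle+O(t^{2+2\alpha_0}).
\end{equation}
Here $\ell$ is pluriharmonic, $q$ is Hermitian with $a+\tr q=0$, and $P$ is a polynomial with $P(0)=0$ and $\deg P\le\gamma$. The coefficients and the remainder are bounded independently of $h$.
\end{lem}

\begin{proof}
The flat cone is bi-Lipschitz to Euclidean space, and its axis has zero capacity. So $h$ is weakly harmonic on the cone, and the De Giorgi--Moser estimates apply. By translation invariance, they also apply to all derivatives of $h$ in $w$ and $\bar w$.

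Expand $h$ in the eigenfunctions of the link, that is, in homogeneous harmonic functions. Each of these is a polynomial in $(w,\bar w)$, since its derivatives of negative degree are locally bounded and hence zero. Its top coefficients are harmonic in $z$, so they are combinations of $z^l$ and $\bar z^l$. The degrees are therefore among the numbers $l/\gamma+m$ with integers $l,m\ge0$. If the degree is at most two, then either $m\le1$, or $m=2$ and $l=0$. These cases give the terms displayed in \eqref{eqn:expand}. The other degrees are at least some $2+2\alpha_0>2$, and at least $12/5$ when $\gamma\le5/4$. Orthogonality bounds the remainder in $L^2$ on small balls, and the local maximum principle bounds it pointwise.
\end{proof}

\subsection{Improvement on a smaller scale}

We use Savin's theorem \cite{Sav} in the following form. Let $v$ be continuous and plurisubharmonic with $\det v=1$ on a ball. If $\sup|v-|x|^2|$ is small, then on the ball of half the radius $v$ is smooth and the $C^{2,1/2}$ norm of $v-|x|^2$ is at most $C\sup|v-|x|^2|$. The theorem applies because $v$ is a viscosity solution \cite{EGZ}.

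\begin{lem}\label{lem:step}
For each sufficiently small $\tau$ there is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$. If $u\in C(\bar B)$ is plurisubharmonic and
\[
\norm{u-U}_B\le\delta,\qquad \big|\det u-|z|^{2\gamma-2}\big|\le\delta^{n+1},
\]
then there is $T\in\mathcal G$ with $|T-\id|\le C\delta$ and
\[
\norm{\tau^{-2}u\circ T\circ S_\tau-U}_{2B}\le\tau^{\alpha_0}\delta .
\]
\end{lem}

\begin{proof}
Consider a sequence of such functions $u$ with $\delta\to0$. Let $v$ solve $\det v=|z|^{2\gamma-2}$ with $v=u$ on $\partial B$. Adding $\delta^{1+1/n}(|x|^2-1)$ to either function makes it a subsolution for the other, so $|u-v|\le\delta^{1+1/n}$. After subtracting a pluriharmonic function, $h_\delta=(v-U)/\delta$ satisfies $|h_\delta|\le2$. Away from the axis, Savin's theorem applies in the coordinates $(z^\gamma/\gamma,w)$. Hence a subsequence of $h_\delta$ converges there, locally in $C^2$, to a function $h$ as in Lemma \ref{lem:harmonic}.

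We claim that the convergence is locally uniform across the axis. Fix $(0,b)\in B$ and $\sigma>0$. Choose $R$ with $|h-h(0,b)|\le\sigma/3$ on $\{|z|\le R,\ |w-b|\le R\}\subset B$. Put $K=4R^{-2}$, and choose $\eta<R$ with $nK\eta^{2\gamma}\le\sigma/3$. The functions
\[
U^\pm=U+\delta h(0,b)\pm\delta\big(\sigma+K|w-b|^2-nK\gamma^{-2}|z|^{2\gamma}\big)
\]
are plurisubharmonic for small $\delta$, and
\[
\det U^\pm=(1\pm\delta K)^{n-1}(1\mp n\delta K)|z|^{2\gamma-2}.
\]
So $U^+$ is a supersolution and $U^-$ is a subsolution. For small $\delta$ we have $U^-\le v\le U^+$ on the boundary of $\{|z|<\eta,\ |w-b|<R\}$. This follows from the convergence on $|z|=\eta$, and from $|h_\delta|\le2$ on $|w-b|=R$. Thus $|h_\delta-h(0,b)|\le\sigma+K|w-b|^2$ inside, which proves the claim.

With the coefficients of \eqref{eqn:expand}, define $T\in\mathcal G$ by
\[
T^{-1}(z,w)=\big(e^{\delta a/(2\gamma)}z,\ e^{\delta q/2}w+\delta P(z)\big).
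\]
On $S_\tau(3B)$ we then have
\[
|u-U\circ T^{-1}-\delta\ell|\le C\tau^{2+2\alpha_0}\delta+o(\delta).
\]
This set contains $TS_\tau(2B)$ for small $\delta$. The lemma follows if $C\tau^{\alpha_0}\le1/2$. The argument is unchanged if $\gamma\in[1,5/4]$ varies along the sequence.
\end{proof}

\begin{lem}\label{lem:iterate}
Let $\alpha=\min\{\alpha_0,1/((n+2)\gamma)\}$, and let $\delta$ be small. Suppose that
\[
\norm{u-U}_B\le\delta,\qquad \det u=|z|^{2\gamma-2}e^F,\qquad \norm F_{C^{0,1}}\le\delta^{n+2}.
\]
Then there is $\Gamma\in\mathcal G$ with $|\Gamma-\id|\le C\delta$ such that
\[
\norm{e^{-F(0)/n}t^{-2}u\circ\Gamma\circ S_t-U}_{\frac12B}\le C\delta t^\alpha\qquad\text{for }0<t\le1 .
\]
In particular, if $\gamma=1$ and $u$ is $C^2$, then $|u_{a\bar b}(0)-\delta_{ab}|\le C\delta$.
\end{lem}

\begin{proof}
Fix $\tau$ so small that $2\tau^{1/\gamma}\le\tau^{(n+1)\alpha}$. Put $u_0=e^{-F(0)/n}u$ and $\delta_j=2\delta\tau^{j\alpha}$. Apply Lemma \ref{lem:step} repeatedly to get $u_{j+1}=\tau^{-2}u_j\circ T_j\circ S_\tau$ with $\norm{u_j-U}_B\le\delta_j$. This is possible because $\det u_j=|z|^{2\gamma-2}e^{F_j}$, where $F_j(0)=0$ and $\Lip F_j\le(2\tau^{1/\gamma})^j\delta^{n+2}$.

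By \eqref{eqn:conj}, the products
\[
\Gamma_j=T_j\,(S_\tau T_{j+1}S_\tau^{-1})\,(S_\tau^2T_{j+2}S_\tau^{-2})\cdots
\]
converge, and $|\Gamma_j-\id|\le C\delta_j$. With $\Gamma=\Gamma_0$ we have $\tau^{-2j}u_0\circ\Gamma\circ S_\tau^j=u_j\circ\Gamma_j$. This proves the estimate for $t=\tau^j$, and the other values of $t$ follow by scaling.
\end{proof}

\subsection{From the potential to the metric}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
A translation in $w$ changes $U$ by a pluriharmonic function. After one fixed rescaling, we may therefore apply Lemma \ref{lem:iterate} at each point $(0,b)$ with $|b|\le1/2$, with $\delta$ as small as we like. We obtain model potentials and metrics
\begin{align*}
U^b&=a_b\beta^{-2}|z|^{2\beta}+|w-b-P_b(z)|^2_{h_b},\\
g^b&=a_b|z|^{2k}|dz|^2+|dw-P_b'(z)dz|^2_{h_b},
\end{align*}
with $|a_b-1|+|h_b-I|+|P_b|\le C\delta$. For a small fixed $t_1$, let
\[
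N_b=\{0<|z|^\beta\le t_1,\ |w-b-P_b(z)|\le|z|^\beta\}.
\]
Given a point of $N_b$, rescale with $t=8^\beta|z|^\beta$ and use the coordinates $(z^\beta/\beta,w)$ on a ball of fixed radius around it. The rescaled $F$ has Lipschitz constant at most $C\delta^{n+2}t^{1/\beta}$. So the case $\gamma=1$ of Lemma \ref{lem:iterate} applies with $C\delta t^\alpha$ in place of $\delta$, and gives
\begin{equation}\label{eqn:nontangential}
|g-g^b|_{g^b}\le C\delta|z|^{\alpha\beta}\qquad\text{on }N_b .
\end{equation}

Next we compare the models. We claim that for $2|b-b'|\le t\le t_1$ and $|z|^\beta\le t$,
\begin{equation}\label{eqn:models}
|a_b-a_{b'}|+|h_b-h_{b'}|+t^{-k/\beta}|P_b'-P_{b'}'|+t^{-1}|P_b-P_{b'}|\le C\delta t^\alpha .
\end{equation}
Suppose that $|P_b-P_{b'}|\le t/2$ on the circle $|z|^\beta=t$, as is true for $t=t_1$. Then the points $(z,b+P_b(z))$ over this circle lie in $N_b\cap N_{b'}$. So \eqref{eqn:nontangential} bounds the first three terms on the circle. The maximum principle and integration from $z=0$ give \eqref{eqn:models}. For small $\delta$, this improves the assumed bound to $t/4$. The claim follows by decreasing $t$ continuously.

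Thus $a_b$ and $h_b$ are H\"older continuous in $b$. On the ball of radius $t$ about $b$, the function $u(0,w)-|w-b|_{h_b}^2$ is within $Ct^{2+\alpha}$ of a pluriharmonic function. So the mollifications of $\ddb(u|_D)$ converge uniformly to $h$, which proves (a).

Let $\chi_t$ be a mollifier supported in $|w|\le t/2$. Put $\phi(0,w)=w$ and
\[
\phi(z,w)=w+\int P_b(z)\chi_t(w-b)\,db,\qquad t=|z|^\beta .
\]
By \eqref{eqn:models}, we have $\Phi(z,w)\in N_w$ and
\[
d\phi-P_w'(z)dz=dw+O(t^\alpha)\big(|dw|+|z|^k|dz|\big).
\]
Hence $\phi(z,\cdot)$ is $C^1$-close to the identity. So $\Phi$ is a homeomorphism near the origin and a diffeomorphism away from $D$. Now (b) follows from \eqref{eqn:nontangential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The equation is \eqref{eqn:ma} with $\mu=-1$, where $\omega_0$ and $f$ depend smoothly on $\beta$. The bound for $\varphi$ in \cite{Kol} and the bound \eqref{eqn:upper} are uniform as $\beta\downarrow1$. By uniqueness, the potentials converge in $C^1$ to that of the smooth K\"ahler--Einstein metric.

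At $p\in D$, choose coordinates with $D=\{z=0\}$ in which this smooth metric is standard at $p$, and dilate a ball of radius $t$ to unit size. Then
\[
\norm{u-U_\beta}_B+\norm F_{C^{0,1}}\le Ct+o(1)\qquad\text{as }\beta\downarrow1,
\]
uniformly in $p$. Fix $t$ with $Ct<\delta_*$ and apply Theorem \ref{thm:eps}.
\end{proof}

\section{Estimates for approximate solutions}\label{sec:approx}

To use Theorem \ref{thm:eps} on the region $|z|\le r$, we need to know the potential only up to an error $o(r^{2\beta})$. We may therefore replace $\omega$ by a metric that is smoothed out on a much smaller scale. In this section $r\to0$, and constants do not depend on $r$. We write $\asymp$ for equality up to such constants.

\subsection{The approximation}

Fix $N\ge2$ with $N\min\{2k,2\}\ge n(2\beta+1)$, and put
\[
\eps=r^N,\qquad \rho=(|s|^2+\eps^2)^{1/2}.
\]
By \eqref{eqn:upper}, convolution in charts gives a smooth $\tilde\varphi$ with $|\tilde\varphi-\varphi|\le r^{2\beta+1}$ and with $d\tilde\varphi$ and $\ddb\tilde\varphi$ bounded. By \cite{Yau}, there is a smooth K\"ahler metric $\omega_r=\omega_0+\ddb\varphi_r$ with
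\begin{equation}\label{eqn:reg}
\omega_r^n=\rho^{2k}e^{f-(1+\mu)\tilde\varphi+\varphi_r}\omega_0^n .
\end{equation}

\begin{lem}\label{lem:approx}
We have
\[
|\varphi_r-\varphi|\le Cr^{2\beta+1},\qquad C^{-1}\rho^{2k}\omega_0\le\omega_r\le C\omega_0,\qquad |\Ric\omega_r|_{\omega_r}\le C\rho^{-2\beta}.
\]
\end{lem}

\begin{proof}
Let $\sigma=r^{2\beta+1}$, so that $0\le\rho^{2k}-|s|^{2k}\le C\sigma^n$. Then $\varphi+C\sigma$ is a supersolution of \eqref{eqn:reg}. Since
\[
\big((1-K\sigma)\omega+K\sigma\omega_0\big)^n\ge(1-K\sigma)^n\omega^n+(K\sigma)^n\omega_0^n,
\]
the function $(1-K\sigma)\varphi-C\sigma$ is a subsolution if first $K$ and then $C$ are large. The comparison principle gives the first estimate. The upper bound for $\omega_r$ is \eqref{eqn:upper}, because $\ddb\log\rho\ge-C\omega_0$. The lower bound then follows from \eqref{eqn:reg}. Finally, \eqref{eqn:reg} gives $|\Ric\omega_r|_{\omega_0}\le C\rho^{-2}$.
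\end{proof}

From now on $g$ is the metric of $\omega_r$, and $\nabla$, $\triangle=g^{a\bar b}\partial_a\partial_{\bar b}$ and $dV$ refer to $g$. Let
\[
\hat g=\rho^{-2\beta}g,
\]
with balls $\hat B(x,M)$ and volume $d\hat V$. As $\hat g\ge C^{-1}\rho^{-2}\omega_0$, the function $\log\rho$ is uniformly Lipschitz for $\hat g$. So on $\hat B(x,1)$, the metric $\hat g$ is comparable to $\rho(x)^{-2\beta}g$, whose Ricci curvature is bounded there. By the Bishop--Gromov theorem, small balls of $\hat g$ are uniformly doubling and have bounded volume. A covering argument gives
\begin{equation}\label{eqn:volume}
\hat V(\hat B(x,M))\le C_M .
\end{equation}

\subsection{Horizontal transport}

Fix a chart $\{|z|\le1/2,\ |w|\le5\}$ with $D=\{z=0\}$. In it $\rho\asymp|z|+\eps$. We call the sets $z=\mathrm{const}$ \emph{fibers}, and write
\begin{equation}\label{eqn:split}
g=|dw-\lambda\,dz|_H^2+c\,|dz|^2 .
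\end{equation}
Here $H=(g_{w_i\bar w_j})\le CI$ and $c=\det g/\det H\asymp\rho^{2k}/\det H$. The vector field $v=\partial_z+\lambda^j\partial_{w_j}$ is orthogonal to the fibers. A curve is \emph{horizontal} if $dw=\lambda\,dz$ along it. The numbers $\lambda^j\det H$ are cofactors of $g$, so
\begin{equation}\label{eqn:lambda}
|\lambda|\det H\le C .
\end{equation}
Because $d\omega_r=0$, transport along horizontal curves preserves the symplectic forms of the fibers. In particular, it preserves the measures
\[
d\nu_z=\det H(z,w)\,dw .
\]

Our energy density is
\[
Q=\sum_j|\nabla\partial_{w_j}|^2=\sum_j|\partial_{w_j}g|_g^2,
\]
where $\partial_{w_j}g$ is obtained by differentiating the coefficients of $g$. Since $H$ is the Gram matrix of the $\partial_{w_j}$, we have $|\nabla H|\le C\sqrt Q$.

\begin{lem}\label{lem:connection}
At points where $\det H\ge\eta$, we have
\[
|d_w\lambda|\le C_\eta\rho^k\sqrt Q,\qquad |\bar v\lambda|\le C_\eta\rho^{2k}\sqrt Q.
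\]
Here $d_w$ is the real differential along the fiber.
\end{lem}

\begin{proof}
At such points $H\asymp I$ and $c\asymp\rho^{2k}$. Differentiate \eqref{eqn:split} in $w_j$ and use the coframe $(dw-\lambda\,dz,dz)$. The mixed components give $|d_w\lambda|\le C\sqrt{cQ}$, and the $dz\,d\bar z$ component gives $|d_wc|\le Cc\sqrt Q$. The bracket $[v,\bar v]$ is tangent to the fibers, with $(1,0)$ part $-(\bar v\lambda^j)\partial_{w_j}$. For $Y$ tangent to the fibers, the identity $d\omega_r(v,\bar v,Y)=0$ reads $\omega_r([v,\bar v],Y)=iYc$. Hence $|\bar v\lambda|\le C|d_wc|$.
\end{proof}

\subsection{The energy estimate}

Choose $K$ with $K-\log\det H\ge1$, and put
\[
\Lambda=\log(K-\log\det H),\qquad L=-\tfrac12\log(|z|^2+\eps^2).
\]
An upper bound for $\Lambda$ is the same as a positive lower bound for $H$.

\begin{lem}\label{lem:energy}
$\displaystyle\int_{|z|\le1/4,\ |w|\le4}L\,\big(Q+|\nabla\Lambda|^2\big)\,dV\le C$.
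\end{lem}

\begin{proof}
Let $G=\log\det g$. Derivatives of $\log\rho$ along the fibers are bounded, so $|G_{w_i\bar w_j}|\le C$. Differentiating the definition of $G$ twice gives
\[
\triangle\tr H=Q+\sum_jG_{w_j\bar w_j}\ge Q-C .
\]
The function $\det H$ is the squared norm of the holomorphic section $\partial_{w_1}\wedge\dots\wedge\partial_{w_{n-1}}$. By the Bochner formula,
\[
\triangle\log\det H\ge H^{i\bar j}G_{w_i\bar w_j}\ge-C\rho^{-2k}.
\]
Hence $\Xi=\tr H-\Lambda$ satisfies
\begin{equation}\label{eqn:sub}
\triangle\Xi\ge Q+|\partial\Lambda|^2-C\rho^{-2k}.
\end{equation}

Let $\chi$ be a fixed cut-off function for the chart, equal to one on the domain of integration. Multiply \eqref{eqn:sub} by $\chi L$ and integrate by parts. The last term contributes at most $C\int L\,dx\le C$, where $dx$ is Lebesgue measure. It remains to bound $\int\Xi\,\triangle(\chi L)\,dV$. The cofactors of $g$ are bounded, and the one that multiplies $\partial_z\partial_{\bar z}$ is $\det H$. Therefore
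\[
\det g\,|\triangle(\chi L)|\le C\,\frac{\eps^2}{\rho^4}\det H+\frac C\rho .
\]
We have $|\Xi|\det H\le C$, and $|\Xi|\le C(1+L)$ by Lemma \ref{lem:approx}. Both $\eps^2\rho^{-4}$ and $(1+L)/\rho$ have bounded Lebesgue integral, which finishes the proof.
\end{proof}

The scale invariant local energy is
\[
E_M(x)=\int_{\hat B(x,M)}\rho^{2\beta}Q\,d\hat V .
\]
We use it only for $|w|\le4$ and small $|z|$, so that the ball lies in the chart. Fubini's theorem, \eqref{eqn:volume} and Lemma \ref{lem:energy} give
\[
|\log r|\int_{|z|\le r,\ |w|\le3}E_M\,\rho^{-2\beta}dV\le C_M
\]
for each fixed $M$ and small $r$. Thus we can choose $M_r\to\infty$ so slowly that
\begin{equation}\label{eqn:EM}
|\log r|^{1/2}\int_{|z|\le r,\ |w|\le3}E_{M_r+1}\,\rho^{-2\beta}dV\le1 .
\end{equation}
Small energy gives a pointwise bound wherever the fiber metric is not degenerate.

\begin{lem}\label{lem:small}
Given $\eta,\delta>0$, there is $\kappa>0$ such that $\det H(x)\ge\eta$ and $E_1(x)\le\kappa$ imply $\rho^{2\beta}Q(x)\le\delta$.
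\end{lem}

The proof is independent of the rest of the argument and is given in Appendix \ref{app:small}.

\section{Almost holomorphic discs}\label{sec:discs}

We keep the chart of Section \ref{sec:approx}. The next proposition supplies the hypothesis of Theorem \ref{thm:eps}.

\begin{prop}\label{prop:box}
Let $W\subset\{z=0,\ |w|<1\}$ be a Borel set with $\int_W(\omega|_D)^{n-1}>0$, and let $\delta>0$. Then there is a holomorphic embedding
\[
\Psi(z,w)=(az,Aw+P(z))
\]
of a neighborhood of $\bar B$ into the chart, with $\Psi(0)\in W$, such that a potential $u$ of some positive multiple of $\Psi^*\omega$ satisfies
\[
\det u=|z|^{2k}e^F,\qquad\norm{u-U_\beta}_B+\norm F_{C^{0,1}(B)}\le\delta .
\]
\end{prop}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If $\Sigma$ had positive mass in some chart, Proposition \ref{prop:box} and Theorem \ref{thm:eps} would produce a regular point in $\Sigma$. So $\Sigma$ has zero mass. The total mass of $(\omega|_D)^{n-1}$ is $\int_D\omega_0^{n-1}$, because $\varphi$ is bounded.

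Now let $k<1$, and suppose that $\Sigma$ contains a ball $\{z=0,\ |w|\le R\}$. A local potential $u$ of $\omega$ then restricts to a maximal plurisubharmonic function on this ball. Let $u_t$ be a radial mollification of $u$ on the scale $t$. From $C^{-1}|z|^{2k}\omega_0\le\omega\le C\omega_0$ we get $|u_t-u|\le Ct^2$ and $(u_t)_{a\bar b}\ge C^{-1}t^{2k}I$. So
\[
u_t-Ct^2+C^{-1}t^{2k}(R^2-|w|^2)
\]
is plurisubharmonic on the ball and at most $u$ on its boundary. Comparing at the center gives $t^{2k}R^2\le Ct^2$, which is false for small $t$.
\end{proof}

The proof of Proposition \ref{prop:box} has three steps. We find horizontal rays along which $H$ does not degenerate, rotate them to sweep out discs, and show that the potential converges near these discs.

\subsection{Good rays}

A \emph{ray} is a horizontal curve $\xi(t)$ with $z=te^{i\theta}$. A family of rays $\xi:[0,r]\to\{|w|<4\}$, indexed by $r\to0$, is \emph{good} if $\det H$ has a positive lower bound on $\xi$ that is independent of $r$, and if for each fixed $M$
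\begin{equation}\label{eqn:good}
\sup_{0\le t\le r}\ \sup_{\hat B(\xi(t),M)}\big(\rho^{2\beta}Q+|H-H(\xi(t))|\big)\to0 .
\end{equation}

\begin{lem}\label{lem:rays}
There is a good family $\xi$ with $\xi(0)\in W$ and $\xi(r)=(re^{i\theta_r},w_r)$ that has the following property. For every $b\in\C^{n-1}$ and $\tau>0$, there is a good family over the same segments whose end points lie within $\tau r^\beta$ of $w_r+r^\beta b$.
\end{lem}

\begin{proof}
Up to a constant, $dV=c\,t\,dt\,d\theta\,d\nu_z$. By Lemma \ref{lem:energy} and \eqref{eqn:EM}, we can choose $\theta_r$ so that along $z=te^{i\theta_r}$,
\begin{equation}\label{eqn:slice}
\int_0^r\!\!\int_{|w|\le3}\Big(L|\nabla\Lambda|^2+|\log r|^{1/2}E_{M_r+1}\rho^{-2\beta}\Big)c\,t\,d\nu_z\,dt\le C .
\end{equation}
Call the fiber over $re^{i\theta_r}$ the outer fiber, and denote its measure by $\nu$. From a point of it with $|w|<2$, follow the ray inward until $t=\eps$ or $|w|=3$. Let $\Theta(w)$ be the supremum of $\Lambda+|\log r|^{1/2}E_{M_r}$ on this arc. We claim that
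\begin{equation}\label{eqn:Theta}
\int_{|w|<2}\Theta\,d\nu\le C .
\end{equation}

On the outer fiber $\int\Lambda\,d\nu\le C$. The speed of the ray is $\sqrt c$, so
\[
\Big(\int\Big|\frac{d\Lambda}{dt}\Big|dt\Big)^2\le C\int L|\nabla\Lambda|^2c\,t\,dt\cdot\int_\eps^r\frac{dt}{tL}.
\]
The last factor is bounded, because $\eps$ is a fixed power of $r$. This is the reason for the weight $L$ and for our choice of $\eps$. Next, the arc has $\hat g$-length at least one. Its length element is $\rho^{-\beta}\sqrt c\,dt\le C\rho^{-2\beta}c\,t\,dt$. Hence
\[
\sup E_{M_r}\le C\int E_{M_r+1}\rho^{-2\beta}c\,t\,dt .
\]
Since the transport preserves $\nu_z$, these bounds and \eqref{eqn:slice} prove \eqref{eqn:Theta}.

Any family of end points on which $\Theta$ is bounded determines a good family. Indeed, $\det H\ge\eta>0$ on the arcs, so they reach $t=\eps$ by \eqref{eqn:lambda}. Also $E_1\to0$ uniformly within any fixed $\hat g$-distance of them. Move away from an arc along a path of bounded $\hat g$-length. As long as $\det H\ge\eta/2$, Lemma \ref{lem:small} gives $\rho^{2\beta}Q=o(1)$, and so $H$ changes by $o(1)$. This proves \eqref{eqn:good} for $t\ge\eps$. While $\det H\ge\eta/2$, the rest of the ray has $\hat g$-speed at most $C/\eps$. So it stays within bounded distance of $\xi(\eps)$ and reaches $D$.

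The measures $\nu_0$ have uniformly bounded densities. They converge weakly to a constant multiple of $(\omega|_D)^{n-1}$, since $\varphi_r\to\varphi$ uniformly. Thus $\nu_0(W)\ge2m$ for some fixed $m>0$. By \eqref{eqn:lambda}, the rays from $W$ that leave $\{|w|<3/2\}$ before time $r$ have measure $O(r)$. So the remaining ones end in a set of $\nu$-measure at least $m$. By \eqref{eqn:Theta} and the weak type inequality for the maximal function, this set contains a point $w_r$ with
\[
\Theta(w_r)\le C,\qquad \int_{|w-w_r|<R}\Theta\,d\nu\le CR^{2n-2}\quad\text{for all }R<1/2 .
\]
The rays ending at $w_r$ are good. By \eqref{eqn:good}, $\det H$ is bounded below on the ball of radius $\tau r^\beta$ about $w_r+r^\beta b$. So this ball contains a point with $\Theta\le C(b,\tau)$.
\end{proof}

\subsection{Construction of the discs}

\begin{lem}\label{lem:disc}
Let $\xi$ be a good family. For small $r$, the rays from $\xi(0)$ in all directions form a smooth graph $w=\psi(z)$ over $|z|\le r$. The point $(z,\psi(z))$ is at bounded $\hat g$-distance from $\xi(|z|)$, and uniformly on the graph
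\begin{equation}\label{eqn:disc}
|\psi_z-\lambda|+|\psi_{\bar z}|=o(1)\rho^k .
\end{equation}
\end{lem}

\begin{proof}
With $z=te^{i\theta}$, the rays solve $\partial_t\psi=e^{i\theta}\lambda(z,\psi)$. As $\omega_r$ is smooth, $\psi$ is smooth near $z=0$. Let $J=\partial_\theta\psi-iz\lambda$, so that $d\psi=\lambda\,dz+J\,d\theta$. Differentiating gives
\[
\partial_tJ=e^{i\theta}d_w\lambda(J)-2it\,\bar v\lambda,\qquad J|_{t=0}=0 .
\]
Let $\det H\ge\eta$ on $\xi$, and fix a large $M$. As long as each circle $|z|=t$ of the graph stays in $\hat B(\xi(t),M)$, Lemma \ref{lem:connection} and \eqref{eqn:good} give
\[
\partial_t|J|\le\delta\,\frac{|J|}{t+\eps}+\delta\,(t+\eps)^k
\]
with $\delta=o(1)$. Hence $|J|\le2\delta t(t+\eps)^k$. The $\hat g$-length of the circle is then at most $C\rho^{-\beta}\sup(t\sqrt c+|J|)\le C(\eta)$. If $M>C(\eta)$, the construction continues up to $t=r$. The bound for $J$ is \eqref{eqn:disc}.
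\end{proof}

\subsection{Convergence of the potentials}

Let $\psi$ be the disc of the family $\xi$ in Lemma \ref{lem:rays}. Subtracting from $\psi$ the Cauchy transform of $\psi_{\bar z}$ gives a holomorphic function $P$ on $|z|<r$. Pull back by the map
\[
\Psi_r(z,w)=(rz,\ P(rz)+r^\beta w),\qquad |z|<1,\ |w|<3,
\]
and put $\tilde\omega=r^{-2\beta}\Psi_r^*\omega_r$. In the decomposition \eqref{eqn:split} of $\tilde\omega$, the matrix $H$ is unchanged, while
\[
\tilde\lambda=r^{-k}(\lambda-P'),\qquad\tilde c=r^{-2k}c .
\]
The disc becomes the graph of $\tilde\psi=r^{-\beta}(\psi-P)$. By \eqref{eqn:disc} and the Calder\'on--Zygmund inequality, $\tilde\psi\to0$ in $W^{1,p}$ for every $p<\infty$.

\begin{lem}\label{lem:limit}
Along a subsequence, there are potentials $\tilde u$ of $\tilde\omega$ which converge uniformly on $\{|z|\le1/2,\ |w|\le1\}$ to
\[
U_\infty=a\beta^{-2}|z|^{2\beta}+|w|^2_{H_\infty}.
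\]
Here $a>0$, and $H_\infty$ is a constant positive definite matrix.
\end{lem}

\begin{proof}
{\bf Step 1.} \emph{Convergence away from the axis.} A compact subset of $\{z\ne0\}$ is mapped to within bounded $\hat g$-distance of $\xi(r)$. The function $\rho^{-2k}\det g$ is uniformly Lipschitz. So by \eqref{eqn:good}, along a subsequence, $H\to H_\infty$ and $\tilde c\to a|z|^{2k}$ uniformly on such sets. Lemma \ref{lem:connection} and \eqref{eqn:disc} give
\[
\tilde\lambda(z,w)=\tilde\psi_z(z)+o(1)
\]
there. Hence $\tilde\omega\to\ddb U_\infty$ in $L^p_{\rm loc}(\{z\neq0\})$ for all $p<\infty$.

{\bf Step 2.} \emph{No mass concentrates on the axis.} For a function $\sigma(z)$, let $\iota_\sigma(z)=(z,\sigma(z))$. By \eqref{eqn:disc},
\begin{equation}\label{eqn:area}
\iota_{\tilde\psi}^*\tilde\omega=(\tilde c+o(1))\,i\,dz\wedge d\bar z .
\end{equation}
On the disc $\tilde c$ is bounded, so it converges to $a|z|^{2k}$ in $L^2$.

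Let $\chi(z)$ be a cut-off function equal to one near $0$, and let $b$ be a constant with $|b|<3$. Apply Stokes' theorem to $\chi\tilde\omega$ on the region swept out by the segments from $\tilde\psi(z)$ to $b$. These segments lie in the fibers, so
\[
\Big|\int\chi\,\iota_b^*\tilde\omega-\int\chi\,\iota_{\tilde\psi}^*\tilde\omega\Big|\le C\int|d\chi|\Big(|d\tilde\psi|+\sup_w|\tilde\lambda|\Big)\to0
\]
uniformly in $b$. Thus the $z\bar z$ component of $\tilde\omega$ has no mass concentrating on $z=0$. As $H$ is bounded and $\tilde\omega\ge0$, we get $\tilde\omega\to\ddb U_\infty$ as currents on the whole domain.

After shrinking the domain slightly, we can therefore choose potentials $\tilde u\to U_\infty$ in $L^1_{\rm loc}$. They are locally uniformly bounded above. By Step 1 and the $W^{2,p}$ estimate, they converge locally uniformly away from the axis. On each fiber the Laplacian of $\tilde u$ is bounded, so Harnack's inequality gives
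\begin{equation}\label{eqn:harnack}
\sup_{|w|\le2}|d_w\tilde u(z,w)|\le C\big(1+|\tilde u(z,w')|\big)\qquad\text{for }|z|\le\tfrac12,\ |w'|\le2 .
\end{equation}

{\bf Step 3.} \emph{Uniform convergence along the discs.} Take any good family over the same segments, with end points $w_r+r^\beta b_r$ and $|b_r|\le3/2$. Let $\psi^\sharp$ be its disc and $\sigma=r^{-\beta}(\psi^\sharp-P)$ the rescaled disc. On $|z|=r$, both $\psi$ and $\psi^\sharp$ solve $\partial_\theta\psi=iz\lambda+o(r^\beta)$. Moreover $r|d_w\lambda|=o(1)$ within distance $2r^\beta$ of $\psi$. By Gronwall's inequality, $\sigma-b_r\to0$ on the unit circle. Since $\sigma_{\bar z}\to0$ uniformly, the Cauchy--Pompeiu formula and the maximum principle give $\sigma-b_r\to0$ on the whole disc.

Let $y=\tilde u\circ\iota_\sigma$. Then
\[
\iota_\sigma^*\bar\partial\tilde u=\bar\partial y+\mathcal E,\qquad \mathcal E=\tilde u_{\bar w}\cdot\overline{\sigma_{\bar z}}\,dz-\tilde u_w\cdot\sigma_{\bar z}\,d\bar z .
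\]
Taking the exterior derivative gives $\ddb y=\iota_\sigma^*\tilde\omega-i\,d\mathcal E$. Put
\[
m=\sup_{|z|\le1/2}|y(z)-U_\infty(z,b_r)| .
\]
By \eqref{eqn:harnack}, $|\mathcal E|\le o(1)(1+m)$. Formula \eqref{eqn:area} and the $L^2$ convergence of $\tilde c$ hold for $\sigma$ as well. Also $y-U_\infty(\cdot,b_r)\to0$ on $|z|=1/2$. Green's formula on the disc therefore gives $m\le o(1)(1+m)$. Hence $m\to0$.

By \eqref{eqn:harnack} again, $d_w\tilde u$ is now uniformly bounded. For any $\tau>0$, Lemma \ref{lem:rays} provides finitely many good families whose points $b_r$ are $\tau$-dense in $\{|w|\le1\}$. So $\limsup\sup|\tilde u-U_\infty|\le C\tau$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
By Lemma \ref{lem:approx}, the form $r^{-2\beta}\Psi_r^*\omega$ has a potential within $Cr$ of $\tilde u$. So this potential also converges uniformly to $U_\infty$. Translate $w$ by $\tilde\psi(0)=o(1)$, so that the origin is mapped to $\xi(0)\in W$. Then compose with a fixed linear map $(z,w)\mapsto(a'z,A'w)$ which sends $\bar B$ into $\{|z|<1/4,\ |w|<1/2\}$ and pulls $U_\infty$ back to a multiple of $U_\beta$. After dividing by this multiple, we have $\norm{u-U_\beta}_B\to0$.

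By \eqref{eqn:lambda} we have $|P-P(0)|\le Cr$, so $|d\Psi_r|\le Cr$ on $|z|\le1/2$. Since $\varphi$ is Lipschitz, \eqref{eqn:ma} gives $\det u=|z|^{2k}e^F$ with $\Lip F\le Cr$. Finally $F(0)\to0$, because $\det u$ converges weakly to $|z|^{2k}$.
\end{proof}

\section{Existence of singular points}\label{sec:cusp}

\subsection{A model case}

For $\beta=2$ the singularity can be seen directly. Let $(Y,\omega_Y)$ be a projective K\"ahler--Einstein manifold of dimension at least two, and $\mathcal L$ a very ample line bundle. For general sections $a$ of $\mathcal L^2$ and $b$ of $\mathcal L^3$, the triple cover
\[
\pi:X=\{y^3+ay+b=0\}\to Y
\]
is smooth, and so is its ramification divisor $D=\{3y^2+a=0\}$. The form $\pi^*\omega_Y$ solves \eqref{eqn:ma} with $\beta=2$. At the points $y=a=b=0$, the kernel $\partial_y$ of $d\pi$ is tangent to $D$, so these points are singular.

Near such a point, $D$ looks on small scales like a double hyperplane. This suggests that for general $\beta$ we should compare with the cone of angle $2\pi\gamma$, where
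\[
\gamma=2\beta-1=2k+1 .
\]
Under the scaling $S_t$, the parabola $z^2+w=0$ converges to a double line exactly when $\gamma>2$, that is, when $\beta>3/2$.

\subsection{Stability of the cusp}

Let $n=2$ and $\beta>3/2$. Call a plurisubharmonic function $u\in C(\bar B)$ \emph{$\delta$-cuspidal} if $\norm{u-U_\gamma}_B\le\delta$ and
\[
\det u=|z^2+\varsigma w+z^3\pi(z)|^{2k}e^F,\qquad F(0)=0,\qquad |\varsigma|+\sup|\pi|+\Lip F\le\delta^4.
\]
Here $\varsigma\ne0$ is a constant and $\pi$ is holomorphic on the unit disc.

\begin{lem}\label{lem:cusp}
Let $u$ be $\delta$-cuspidal with $\delta$ small. Then there is no $\eta>0$ such that $\ddb u\ge\eta\,i\,dz\wedge d\bar z$ on the curve $\{z^2+\varsigma w+z^3\pi(z)=0\}\cap\frac12B$.
\end{lem}

\begin{proof}
Fix $\alpha<\alpha_0$ with $0<4\alpha<\min\{1/\gamma,1-2/\gamma\}$. We take $\tau$ small, and then $\delta$ small. Since $2k>1$, we have $|\det u-|z|^{2\gamma-2}|\le C\delta^4$. So Lemma \ref{lem:step} applies and gives $T=(az,Aw+P(z))$. We have
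\[
\det(u\circ T)=|p(z)+\varsigma_1w|^{2k}e^{F\circ T},
\]
where $\varsigma_1=a^{-2}A\varsigma$ and
\[
p(z)=z^2+az^3\pi(az)+a^{-2}\varsigma P(z).
\]
The function $p$ has a critical point $z_0$ with $|z_0|\le C\delta|\varsigma|$. Then $w_0=-p(z_0)/\varsigma_1$ satisfies $|w_0|\le C\delta^2|\varsigma|$. Put
\[
u'(x)=\kappa\tau^{-2}\,u\circ T\big((z_0,w_0)+S_\tau x\big).
\]
For a suitable $\kappa=1+O(\delta^4)$, the function $\det u'$ again has the required form, with
\[
\varsigma'=(1+O(\delta))\tau^{1-2/\gamma}\varsigma,\qquad \sup|\pi'|+\Lip F'\le C\tau^{1/\gamma}\delta^4 .
\]
Moreover $\norm{u'-U_\gamma}_B\le\tau^{\alpha_0}\delta+C_\tau\delta^4$. So $u'$ is $\tau^\alpha\delta$-cuspidal.

By iteration we get cuspidal functions $u_j=\kappa_j\tau^{-2j}u\circ\Psi_j$, where $\Psi_j(B)\subset\frac12B$ for $j\ge1$. The first component of $\Psi_j$ is $z_j+a_jz$. The errors are summable, so
\[
\kappa_j\asymp1,\qquad a_j\asymp\tau^{j/\gamma},\qquad|\varsigma_j|\asymp\tau^{j(1-2/\gamma)} .
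\]
The curve of $u_j$ contains a graph over $|z|\le|\varsigma_j|^{1/2}/2$ which lies in $B$. Its image under $\Psi_j$ is a piece of the original curve. This piece is a graph over a disc of radius $\asymp\tau^{j/2}$, and on it $u$ differs from a harmonic function by $O(\tau^{2j})$. The lower bound in the statement would give $\eta\tau^j\le C\tau^{2j}$ for all $j$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}

It is enough to treat $n=2$. The other cases follow by taking products with hyperbolic curves.

Let $X\subset\mathbb P^3$ be a smooth surface of degree $d>4+2k$. Choose general homogeneous coordinates $x_0,\dots,x_3$, and let $D_0=X\cap\{x_1=0\}$. The class $K_X+(1-\gamma)D_0$ is ample. Let $\omega$ be the K\"ahler--Einstein metric with angle parameter $\gamma$ along $D_0$.

Near all but finitely many points of $D_0$, the functions $z=x_1/x_0$ and $w=x_2/x_0$ are coordinates. For all but finitely many $b$, the quadric $q_b=x_0(x_2-bx_0)$ has only simple zeros on $D_0$. Points have no mass for $\omega|_{D_0}$. So Proposition \ref{prop:box}, applied with angle parameter $\gamma$ and accuracy $\delta^5$, gives a map $\Psi(z,w)=(az,Aw+P(z))$ for which $b=P(0)$ is not one of these exceptional values.

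For small $\sigma\neq0$, the curve
\[
D_\sigma=X\cap\{x_1^2+\sigma q_b=0\}
\]
is smooth. Away from the base points of the pencil this is Bertini's theorem, and at the base points it holds because the zeros of $q_b$ are simple. The class $K_X+(1-\beta)D_\sigma$ equals $K_X+(1-\gamma)D_0$. The K\"ahler--Einstein equation with angle $2\pi\beta$ along $D_\sigma$ is
\[
(\omega_0+\ddb\varphi_\sigma)^2=|x_1^2+\sigma q_b|^{2k}e^{f+\varphi_\sigma}\omega_0^2,
\]
where $\omega_0$ and $f$ do not depend on $\sigma$. For $\sigma=0$ this is the equation of $\omega$. By \cite{Kol}, \eqref{eqn:upper} and uniqueness, $\varphi_\sigma\to\varphi_0$ in $C^1$.

Pulling back by $\Psi$, we get potentials $u_\sigma\to u$ with
\[
\det u_\sigma=\big|z^2+\sigma a^{-2}(Aw+P(z)-b)\big|^{2k}e^{F_\sigma},
\]
and $F_\sigma\to F$ in $C^1$ near $\bar B$. As in the proof of Lemma \ref{lem:cusp}, a translation of size $O(\sigma)$ removes the term linear in $z$. After multiplying $u_\sigma$ by a constant $1+O(\delta^5)$, we obtain a $\delta$-cuspidal function for small $\sigma\ne0$. By Lemma \ref{lem:cusp}, the restriction of $\omega_0+\ddb\varphi_\sigma$ to $D_\sigma$ is not bounded below by a K\"ahler form. By Definition \ref{defn:regular}(a) and the compactness of $D_\sigma$, some point of $D_\sigma$ is singular. \qed

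\appendix

\section{Proof of Lemma \ref{lem:small}}\label{app:small}

We use three local consequences of a lower Ricci bound, none of which needs a lower volume bound: the mean value inequality \cite{LS}, the Poincar\'e inequality \cite{Bus}, and the existence of cut-off functions with bounded Laplacian \cite{CC0}.

We also use the structure of noncollapsed limits with bounded Ricci curvature \cite{And,CC0,CC1,CN}. The regular set of such a limit is open, and the convergence on it is in $C^{1,\alpha}$ and weakly in $W^{2,p}$. Iterated tangent cones are metric cones. If the limit has a singular point, then some iterated tangent cone has the form $\mathbb R^m\times C(Y)$, where $Y$ is smooth, compact, connected and not a unit sphere. By \cite{CN}, $\dim C(Y)\ge4$.

Consider a sequence of metrics and points $x$ with $\det H(x)\ge\eta$ and $E_1(x)\to0$. Let $R$ be a small fixed multiple of $\rho(x)^\beta$, and write $B_R$ for the $g$-ball about $x$. We may assume that $B_{4R}\subset\hat B(x,1)$ and that $|\Ric|\le R^{-2}$ there.

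{\bf Step 1.} \emph{The balls do not collapse.} The holomorphic function $\zeta=\rho(x)^kz$ satisfies $|\partial\zeta|^2\asymp\det H$ on $B_{4R}$. Moreover, $dV$ is comparable to Lebesgue measure in the coordinates $(\zeta,w)$. Let $\Omega=\zeta(B_R)$, which is open. Since $H\le CI$, the ball $B_{2R}$ contains the Euclidean fiber ball of radius $R/C$ about each point of $B_R$. Hence
\[
V(B_{2R})\ge C^{-1}R^{2n-2}|\Omega| .
\]

Take a smooth domain $\Omega'\subset\Omega$ containing $\zeta(\bar B_{R/2})$. Solve $T_{\zeta\bar\zeta}=-1$ on $\Omega'$ with zero boundary values. Symmetrization gives $0\le T\le C|\Omega|$, and we have $\triangle(T\circ\zeta)=-|\partial\zeta|^2$. By the Bochner formula, the mean value inequality applies to $|\partial\zeta|^2$. Integrating against a cut-off function, we get
\begin{equation}\label{eqn:mean}
\eta\le C|\partial\zeta|^2(x)\le\frac C{V(B_{R/4})}\int_{B_{R/4}}|\partial\zeta|^2dV\le\frac{C|\Omega|}{R^2}.
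\end{equation}
Thus $V(B_{2R})\ge C^{-1}\eta R^{2n}$.

{\bf Step 2.} \emph{The limit is smooth.} Rescale so that $R=1$, and rescale the fields $\partial_{w_j}$ so that their Gram matrix is still $H$. These holomorphic vector fields are bounded, and their covariant derivatives tend to zero in $L^2$. By the Poincar\'e inequality, along a subsequence $H$ converges in $L^2(B_1)$ to a constant matrix. This matrix is positive definite by \eqref{eqn:mean}.

Pass to a Gromov--Hausdorff limit. A holomorphic vector field $Z$ satisfies $\nabla^*\nabla Z=\Ric(Z)$, so the fields converge in $C^1$ on the regular set. Their real and imaginary parts give $2n-2$ linearly independent parallel vector fields there, with constant Gram matrix. Such fields pass to the regular part of every iterated tangent cone.

Suppose that there is a singular point in $B_1$, and take $\mathbb R^m\times C(Y)$ as above. Since $m\le2n-4$, one of the fields has a nonzero component $Z$ along $C(Y)$. This component is parallel. Its inner product with the Euler field is a nonzero function on $C(Y)$, homogeneous of degree one, with vanishing Hessian. By Obata's theorem $Y$ is the unit sphere, which is a contradiction.

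So the limit of the points $x$ is regular, and the $C^1$ convergence gives $R^2Q(x)\to0$. This proves the lemma. \qed

\end{document}
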